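\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\of}{\mathcal{O}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
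\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title{Arithmetically Cohen--Macaulay bundles on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every projective hyperk\"ahler manifold, of any dimension and deformation type, carries an arithmetically Cohen--Macaulay vector bundle with respect to any given ample line bundle. Hence Hochster's small Cohen--Macaulay conjecture, which is false in general, holds for the cones over these manifolds. It also holds for every singularity resolved by a hyperk\"ahler divisor with ample conormal bundle. The bundles are the traceless parts of rigid Azumaya algebras, obtained by lifting to characteristic zero the Frobenius pushforward of the structure sheaf of an ordinary reduction.
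\end{abstract}
\maketitle

\section{Introduction}

In this note we construct vector bundles without intermediate cohomology on all polarized hyperk\"ahler manifolds. Let $X$ be a smooth projective variety and $H$ an ample line bundle. A non-zero vector bundle $\mE$ is \emph{arithmetically Cohen--Macaulay} (aCM) if $H^i(X,\mE\otimes H^t)=0$ for $0<i<\dim X$ and all $t\in\ZZ$. Such a bundle amounts to a graded maximal Cohen--Macaulay module over the section ring $R(X,H)=\bigoplus_{t\geq 0}H^0(X,H^t)$. Its completion is a \emph{small Cohen--Macaulay module}, that is, a non-zero finitely generated module whose depth is the dimension of the ring.

Hochster conjectured in \cite{hoc} that every complete local domain has such a module. In positive characteristic the rings $R(X,H)$ always have one, by an argument with the Frobenius which goes back to Hartshorne, Hochster and Peskine--Szpiro, see \cite[Cor. 4.5]{st}. Over $\CC$ the situation is different. Anghel \cite{an1} recently found polarized surfaces of general type with no aCM bundles, and the local conjecture was disproved shortly afterwards, see \cite{chen,oai} and the survey \cite{an2}. It is now a real question which polarized manifolds carry aCM bundles.

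For a Fano manifold the structure sheaf is aCM, so the next case is $c_1(X)=0$. Two of the three building blocks of the Beauville--Bogomolov decomposition are easy. On a strict Calabi--Yau manifold one takes again $\of_X$. On an abelian variety one takes a non-trivial flat line bundle; see \cite{av,mad} for further results on irregular varieties. On a hyperk\"ahler manifold of dimension $2n\geq 4$ neither is available. The ring $R(X,H)$ has dimension $2n+1$ and depth $3$. When $\Pic(X)=\ZZ H$ it is factorial, so no module of rank one will do. The criteria of \cite[Thm 3.2]{st} and \cite{xie} concern rings whose depth is one less than the dimension, and do not apply. The existence of Ulrich bundles for large multiples of a polarization, \cite{ul}, gives modules over high Veronese subrings of $R(X,H)$, but not over the ring itself. To our knowledge, for an arbitrary polarization the problem was open already for fourfolds of K3$^{[2]}$-type.

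We solve it with no assumption on the deformation type, on the Betti numbers or on the polarization, and for every member of the moduli space.

\begin{theorem}[See Thm \ref{thm:table}, Cor. \ref{cor:graded}, Thm \ref{thm:local}]\label{thm:intro}
Let $X$ be a projective hyperk\"ahler manifold of dimension $2n$ and $H$ an ample line bundle. For infinitely many primes $p$ there is a vector bundle $\mE$ on $X$, of rank $p^{2n}-1$, whose cohomology table is
\[
h^i(X,\mE\otimes H^t)=
\begin{cases}
\chi(H^{pt})-\chi(H^t) & (i=0,\ t>0)\\
\chi(H^{pt})-\chi(H^t) & (i=2n,\ t<0)\\
0 & \textrm{otherwise}.
\end{cases}
\]
In particular $\mE$ is aCM, and $R(X,H)$ has a graded maximal Cohen--Macaulay module. Moreover, every complete normal isolated singularity having a projective resolution whose exceptional locus is a hyperk\"ahler divisor with ample conormal bundle has a small Cohen--Macaulay module.
\end{theorem}

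The existence of aCM bundles follows for all projective manifolds with $c_1=0$, except for those covered by a product of two or more strict Calabi--Yau manifolds, see Corollary \ref{cor:ktrivial}. We do not settle that case, and the bundles $\mE$ are not Ulrich.

The plan is the following. On an ordinary reduction $X_0$ of $X$ modulo $p$, the bundle $F_*\of/\of$ has the table above. One cannot hope to lift the Frobenius $F$, but we lift $F_*\of$ as a \emph{non-commutative} algebra. The symplectic form of $X_0$ is fixed by the Cartier operator, and this makes $F_*\of$ a twisted form of the reduction modulo $p$ of a quantum torus at a $p$-th root of unity. We show that the corresponding torsor deforms along with $X_0$ to any lifting, after a finite base change. In characteristic zero it yields an Azumaya algebra, and $\mE$ is its traceless part.

The idea of quantizing $F_*\of$ to an Azumaya algebra is due to Bezrukavnikov and Kaledin \cite{bk08}. Kaledin \cite{kal} combined it with a lifting to characteristic zero to obtain tilting bundles on symplectic resolutions. Their quantizations live in characteristic $p$ and need a locally exact symplectic form, which an ordinary reduction does not have; this is why we work at a root of unity. Rigid bundles whose traceless endomorphisms are acyclic were found on manifolds of K3$^{[n]}$-type by O'Grady \cite{og22,og24}, see also Markman \cite{mar}, and our algebras have the same discriminants, see Remark \ref{rmk:modular}. What matters here is that the specialization to $F_*\of$ controls the cohomology of every twist, on the given manifold.

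\subsection*{Notation}
A hyperk\"ahler manifold is a simply connected smooth complex projective variety such that $H^0(\Omega^2)$ is spanned by a symplectic form. We write $\mE(t)$ for $\mE\otimes H^t$. Given an odd prime $p$, we set $k=\overline{\FF}_p$, $W=W(k)$, $K=W[1/p]$, $\fo=W[\zeta]$ and $\pi=\zeta-1$, where $\zeta$ is a primitive $p$-th root of unity. Artinian rings are local with residue field $k$. A small extension is a surjection $\Lambda'\to\Lambda$ of such rings whose kernel $(\eps)$ has length one. Torsors are taken in the fppf topology.

\section{The construction}

We fix a hyperk\"ahler manifold $X$ of dimension $2n$ and an ample line bundle $H$, and we set $h=h^{1,1}(X)$. This section is devoted to the following result.

\begin{theorem}\label{thm:table}
For infinitely many primes $p$ there is an Azumaya algebra $\mA$ on $X$, of rank $p^{2n}$, such that $\mE=\mA/\of_X$ has the cohomology table of Theorem \ref{thm:intro}.
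\end{theorem}

We begin by choosing the prime. Let $p>2n$. A \emph{good model} of $(X,H)$ is a smooth projective $\ZZ_p$-scheme $\mX$ with an ample line bundle, again called $H$, which becomes isomorphic to $(X,H)$ under some isomorphism $\overline K\cong\CC$, and such that $X_0=\mX\otimes k$ has the following properties:
\begin{enumerate}
\item[(a)] $X_0$ has the same Hodge numbers as $X$;
\item[(b)] a generator $\sigma$ of $H^0(X_0,\Omega^2)$ is everywhere non-degenerate;
\item[(c)] if $\tau$ generates $H^2(X_0,\of)$, then $\tau^n\neq0$ and $\tau^{n-1}\colon H^1(X_0,\Omega^2)\to H^{2n-1}(X_0,\Omega^2)$ is injective;
\item[(d)] the Frobenius acts non-trivially on $H^2(X_0,\of)$.
\end{enumerate}
Condition (d) is what we mean by ordinary. We obtain it by the argument used for K3 surfaces in \cite{jr,bz}.

\begin{lemma}\label{lem:model}
Good models exist for infinitely many $p$.
\end{lemma}

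\begin{proof}
Spread $(X,H)$ out to a smooth polarized family over a finitely generated subring $T\subset\CC$. Over $\CC$ property (c) holds, since it is the complex conjugate of a consequence of the isomorphisms $\sigma^n\colon\of\to\Omega^{2n}$ and $\sigma^{n-1}\colon\Omega^1\to\Omega^{2n-1}$. After localizing, we may thus assume that $T$ is smooth over $\ZZ$ and that all geometric fibres satisfy (a), (b) and (c).

Choose a homomorphism $T\to\of_E[1/N]$, with $E$ a number field, and let $X_E$ be the fibre over $E$. Set $b=b_2(X)$ and fix a prime $\ell>2b$. Enlarging $E$, we may assume that its Galois group acts trivially modulo $\ell$ on a stable lattice in $H^2(X_{\overline E},\QQ_\ell(1))$. Let $v$ be a place of $E$ with residue field $\FF_p$, where $p\nmid N\ell$, and let $a_v$ be the trace of the geometric Frobenius on $H^2(X_{\overline E},\QQ_\ell)$. By \cite{del74} it is an integer with $|a_v|\leq bp$, and by \cite{km} it is also the trace of the Frobenius on the second crystalline cohomology group of the fibre $X_v$. By (a) the crystalline cohomology is torsion-free, so it reduces modulo $p$ to the de Rham cohomology. The Frobenius kills the first step of the Hodge filtration. Hence $a_v \bmod p$ is its trace on $H^2(X_v,\of)$.

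If (d) fails at $v$, then $a_v/p$ is an integer in $[-b,b]$ congruent to $b$ modulo $\ell$, so $a_v/p=b$. Suppose that this happens for all but finitely many such $v$. By Chebotarev's theorem the semisimplification of $H^2(X_{\overline E},\QQ_\ell(1))$ is trivial. This is impossible, because $h^{2,0}\neq0$ gives a non-zero Hodge--Tate weight, \cite{fal}. So for infinitely many $p$ there is a point $T\to\FF_p$ whose fibre satisfies (d).

Take \'etale coordinates on $\Spec T$ near this point, and lift their values to algebraically independent elements of $\ZZ_p$. By Hensel's lemma the point lifts to an injection $T\to\ZZ_p$. The fields $\overline K$ and $\CC$ have the same transcendence degree over $T$, so they are isomorphic over $T$, and the pullback of the family to $\ZZ_p$ is a good model.
\end{proof}

From now on we fix a good model, and $\mX$ will denote its base change to $W$. Let $F\colon Y\to X_0$ be the relative Frobenius. Here $Y$ is a second copy of $X_0$, and we identify the two topological spaces by means of $F$. We write $\mB^j\subset\mZ^j\subset\Omega^j_Y$ for the sheaves of locally exact and of closed forms. In particular $\mB^1\cong F_*\of_Y/\of_{X_0}$.

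By (a) and semicontinuity, $\dim H^m_{\dR}(Y)$ is the sum of the Hodge numbers of weight $m$. Hence the Hodge and the conjugate spectral sequences degenerate, and $\sigma$ is closed. By (c) and (d) the Frobenius is bijective on $H^*(X_0,\of)=k[\tau]/(\tau^{n+1})$, so
\begin{equation}\label{eq:acyclic}
H^i(\mB^1)=0\quad\textrm{for all } i.
\end{equation}
The Cartier operator $C$ on $H^0(\Omega^{2n})=k\sigma^n$ is dual to the Frobenius on $H^{2n}(\of)$, so $C(\sigma)^n=C(\sigma^n)\neq0$. We rescale the form $\sigma$ on $Y$ in such a way that
\begin{equation}\label{eq:cartier}
C(\sigma)=\sigma.
\end{equation}
Its Poisson bracket is $\of_{X_0}$-bilinear. Finally, $X_0$ has no non-trivial connected finite \'etale covers, because the specialization map of fundamental groups is surjective.

We now describe the local model. Set $r=p^{2n}$, and let $A$ be the $\fo$-algebra generated by $u_1,\ldots,u_{2n}$ with the relations
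\[
u_i^p=1\quad(1\leq i\leq 2n),\qquad u_iu_{n+i}=\zeta\,u_{n+i}u_i\quad(1\leq i\leq n),
\]
all other pairs of generators commuting. It is free of rank $r$, and $A[1/p]$ is the algebra of matrices of size $p^n$. Its reduction is the commutative algebra
\[
B=A/\pi A=k[x_1,\ldots,x_{2n}]/(x_1^p,\ldots,x_{2n}^p),\qquad x_i=u_i-1.
\]
The module $\Omega^1_B$ is free on the $dx_i$. The operation $(ab-ba)/\pi$ on $A$ induces on $B$ the Poisson bracket with $\{u_i,u_{n+i}\}=u_iu_{n+i}$, which is the bracket of the symplectic form
\[
\omega=\sum_{i=1}^n\frac{du_i}{u_i}\wedge\frac{du_{n+i}}{u_{n+i}}.
\]
Let $G$ be the $k$-group scheme of automorphisms of $(B,\omega)$. Let $\mG$ be the schematic closure of the generic fibre $\PGL_{p^n}$ in the automorphism group scheme of $A$. It is a flat affine group scheme of finite type over $\fo$, so its special fibre $\mG_k$ has dimension $r-1$. By flatness $\mG$ preserves the operation $(ab-ba)/\pi$, hence $\mG_k$ is a closed subgroup of $G$.

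\begin{proposition}\label{prop:torsor}
There is a $\mG_k$-torsor $P_0\to X_0$ whose associated Poisson algebra $P_0\times^{\mG_k}B$ is $F_*\of_Y$. The scheme $P_0$ is smooth over $k$.
\end{proposition}

The proof rests on a Darboux lemma for $B$. Symplectic forms on such algebras are classified in \cite{skr}, but the case we need follows from a dimension count. Let $\fn=(x_1,\ldots,x_{2n})$, and let $\Gamma$ be the group scheme of automorphisms of $B$ preserving $\fn$. It is open in the affine space $\fn^{\oplus 2n}$, hence smooth of dimension $2n(r-1)$. The de Rham cohomology of $B$ is the exterior algebra on the classes of the forms $x_i^{p-1}dx_i$. Thus a closed $2$-form can be written uniquely as
\[
\eta=\eta'+\sum_{i<j}c_{ij}\,x_i^{p-1}x_j^{p-1}dx_i\wedge dx_j,\qquad \eta'\in d\Omega^1_B,\quad c_{ij}\in k.
\]
Let $\sum_{i<j}a_{ij}\,dx_i\wedge dx_j$ be the value of $\eta$ at the origin. We call $V$ the variety of closed $2$-forms for which this value is non-degenerate and $c_{ij}=a_{ij}^p$ for all $i<j$. Expanding $du_i/u_i=dx_i/(1+x_i)$, one sees that $\omega\in V$.

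\begin{lemma}\label{lem:darboux}
With the above notation:
\begin{itemize}
\item the orbit map $\Gamma\to V$ of $\omega$ is well defined, smooth and surjective, and $G\cap\Gamma$ is smooth;
\item $G/(G\cap\Gamma)\cong\Spec B$, and $\mG_k$ is an open subgroup of $G$.
\end{itemize}
\end{lemma}

\begin{proof}
The closed $1$-forms on $B$ form a space of dimension $r-1+2n$, so $d\Omega^1_B$ has dimension $(2n-1)(r-1)$. The map $\eta\mapsto\eta'$ identifies $V$ with an open subset of $d\Omega^1_B$. Hence $V$ is smooth and irreducible of that dimension.

The map $f\mapsto[f^{p-1}df]$ from $\fn$ to $H^1_{\dR}(B)$ is additive, $p$-linear, and zero on $\fn^2$. Therefore an element of $\Gamma(k)$ with linear part $g$ acts on $(a_{ij})$ through $\bigwedge^2g$, and on $(c_{ij})$ through the matrix whose entries are the $p$-th powers of those of $\bigwedge^2g$. As $\Gamma$ and $V$ are reduced, $\Gamma$ acts on $V$.

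The differential of the orbit map of $\eta\in V$ sends a vector field $\xi$ vanishing at the origin to $d(\iota_\xi\eta)$. Its kernel is isomorphic to the space of closed $1$-forms vanishing at the origin, which has dimension $r-1$. So its rank is $(2n-1)(r-1)=\dim V$. All orbit maps are thus smooth and all orbits are open. Since $V$ is irreducible there is only one orbit, and the stabilizer $G\cap\Gamma$ of $\omega$ is smooth of dimension $r-1$.

The group scheme $\mu=\mu_p^{2n}$ acts on $A$ by rescaling the generators. It is flat over $\fo$, so $\mu\subset\mG$. Its special fibre acts simply transitively on $\Spec B$, by translations. Hence $G/(G\cap\Gamma)\cong\Spec B$, and multiplication gives isomorphisms of schemes
\[
\mu_k\times(G\cap\Gamma)\cong G,\qquad \mu_k\times(\mG_k\cap\Gamma)\cong\mG_k.
\]
So $\mG_k\cap\Gamma$ is a closed subgroup of dimension $r-1$ of the smooth group $G\cap\Gamma$. It contains the identity component, and therefore it is open.
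\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:torsor}]
Let $P\to X_0$ be the scheme of Poisson isomorphisms between $B\otimes\of_{X_0}$ and $F_*\of_Y$. Let $U\subset Y$ be an affine open set with \'etale coordinates $y_1,\ldots,y_{2n}$. The pullback of $F_*\of_Y$ along the flat map $F\colon U\to X_0$ is $\of(U)\otimes B$, where $x_i=1\otimes y_i-y_i\otimes1$. Since $\Omega^1_{Y/X_0}=\Omega^1_Y$, the form $\sigma$ defines a morphism from $U$ to the space of closed $2$-forms on $B$.

Near a closed point of $U$ write $\sigma=\sum f_{ij}\,dx_i\wedge dx_j$, where the $x_i$ are the coordinates centred at that point. By \eqref{eq:cartier}, $\sigma$ differs from $\sum f_{ij}^p\,x_i^{p-1}x_j^{p-1}dx_i\wedge dx_j$ by an exact form. Modulo $(x_1^p,\ldots,x_{2n}^p)$ this says that $c_{ij}=a_{ij}^p$. As $U$ is reduced, our morphism factors through $V$. By Lemma \ref{lem:darboux} it lifts to $\Gamma$ on a smooth cover of $U$, and on this cover $P$ has a section. So $P$ is a $G$-torsor.

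We have $Y=P\times^G\Spec B=P/(G\cap\Gamma)$. Both $Y$ and $G\cap\Gamma$ are smooth, hence so is $P$. Since $\mG_k$ is open in $G$, the map $P/\mG_k\to X_0$ is a finite \'etale cover, and it has a section. The preimage $P_0$ of this section is open in $P$, and it is the required torsor.
\end{proof}

Our next task is to deform the pair $(X_0,P_0)$. For an Artinian $\fo$-algebra $\Lambda$, let $\Def(X_0,P_0)(\Lambda)$ be the set of isomorphism classes of pairs $(X_\Lambda,P_\Lambda)$, where $X_\Lambda$ is a flat deformation of $X_0$ and $P_\Lambda$ is a $\mG$-torsor on $X_\Lambda$ lifting $P_0$. Such a pair gives a locally free $\of_{X_\Lambda}$-algebra $\mA_\Lambda=P_\Lambda\times^{\mG}A$, with $\mA_\Lambda\otimes k=F_*\of_Y$. Since $H^0(X_0,T_{X_0})=0$, the deformations of $X_0$ alone are pro-represented by a quotient $S$ of $\fo[[s_1,\ldots,s_h]]$.

\begin{proposition}\label{prop:def}
The functor $\Def(X_0,P_0)$ is pro-represented by a power series ring $S'$ in $h$ variables over $\fo$, and the forgetful map $S\to S'$ is finite.
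\end{proposition}

We need two lemmas. The first concerns the sheaf $\mT\subset T_Y$ of vector fields preserving $\sigma$, which governs the deformations of the pair. Contraction with $\sigma$ identifies the inclusion $\mT\subset T_Y$ with $\mZ^1\subset\Omega^1_Y$.

\begin{lemma}\label{lem:inj}
We have $h^i(\mT)=h^{1,i}(X)$ for all $i$, and $H^i(\mT)\to H^i(T_Y)$ is injective for $i=1,2$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:acyclic} and the Cartier sequence $0\to\mB^1\to\mZ^1\to\Omega^1_{X_0}\to0$. The kernel of $H^1(\mZ^1)\to H^1(\Omega^1_Y)$ is a quotient of $H^0(\mB^2)$, which is zero by \eqref{eq:cartier}.

For $i=2$, consider the map $H^2(\mZ^1)\to H^3_{\dR}(Y)$. It factors through $\HH^3(\of_Y\to\mZ^1)$, which injects into $H^3_{\dR}(Y)$ because the conjugate spectral sequence degenerates. The kernel of $H^2(\mZ^1)\to\HH^3(\of_Y\to\mZ^1)$ is the image of $d\colon H^2(\of_Y)\to H^2(\mZ^1)$, and this map factors through $H^2(\mB^1)=0$. So $H^2(\mZ^1)$ injects into $H^3_{\dR}(Y)$.

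Let $\alpha\in H^2(\mZ^1)$ have zero image in $H^2(\Omega^1_Y)$. Its de Rham class then comes from a class $\alpha'\in\HH^3(\Omega_Y^{\geq2})$. The latter group equals $H^1(\Omega^2_Y)$, by the degeneration of the Hodge spectral sequence and $h^{3,0}=0$. All the complexes involved are $\of_{X_0}$-linear, so $\tau$ acts compatibly on their cohomology. Now $\tau^{n-1}\alpha$ lies in $H^{2n}(\mZ^1)$, which is zero since $h^{1,2n}=0$. As $\HH^{2n+1}(\Omega_Y^{\geq2})$ injects into $H^{2n+1}_{\dR}(Y)$, we get $\tau^{n-1}\alpha'=0$. Projecting to $H^{2n-1}(\Omega^2_Y)$ gives $(F^*\tau)^{n-1}\alpha'=0$. By (c) and (d) we have $\alpha'=0$, and so $\alpha=0$.
\end{proof}

If $b_3(X)=0$, then $H^2(\mT)=0$ and there will be no obstructions. The second lemma is only needed when $b_3(X)\neq0$. Fix a finite affine open cover $\fU$ of $\mX$, closed under intersections. An \emph{associative deformation} of $Y$ over an Artinian $W$-algebra $\Lambda$ is a presheaf $\mD$ of flat associative $\Lambda$-algebras on $\fU$, with an isomorphism between $\mD\otimes k$ and the presheaf $U\mapsto\of(U\cap Y)$.

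\begin{lemma}\label{lem:assoc}
Associative deformations of $Y$ lift along every small extension.
\end{lemma}

\begin{proof}
The commutator of a deformation over $k[\eps]$ is an element of $H^0(\bigwedge^2T_Y)\cong k$, and the commutative deformations over $k[\eps]$ are classified by $H^1(T_Y)$. So the tangent space has dimension at most $h+1$. Flat deformations can be glued over fibre products of Artinian rings, so by \cite[Thm 2.11, Lemma 3.4]{sch} the functor has a hull $Q=W[[z_0,\ldots,z_h]]/J$. We will show that $J=0$, by producing enough deformations in characteristic zero.

Fix $m\geq2$, and set $L=W[t_0,\ldots,t_h]/(t_0,\ldots,t_h)^m$. The deformations of $\mX_K$ are unobstructed, \cite{bog}. Hence there is a deformation of $\mX_K$ over $K[t_1,\ldots,t_h]/(t_1,\ldots,t_h)^m$ with bijective Kodaira--Spencer map. By \cite[Thm 5.5]{del68} its relative Hodge cohomology is free and commutes with base change, and the Hodge spectral sequence degenerates. So this family has a closed non-degenerate relative $2$-form, and its de Rham cohomology surjects onto the cohomology of its structure sheaf. By \cite[Thm 1.8]{bk04}, such a family has a quantization: a flat deformation of its structure sheaf in one more formal variable $t_0$, whose commutator is $t_0$ times the Poisson bracket modulo $t_0^2$. Truncating and taking sections, we obtain a presheaf $\mD_K$ of flat $L[1/p]$-algebras on $\fU$ which deforms $U\mapsto\of(U_K)$. For every non-zero $\lambda\in K^{h+1}$, the first-order deformation obtained by setting $t_i=\lambda_i\eps$ is non-trivial. Indeed, it is not commutative if $\lambda_0\neq0$, and it has a non-zero Kodaira--Spencer class otherwise.

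We now clear denominators. The polydifferential Hochschild complex of $\of(U_K)$ is quasi-isomorphic to the full one. So we can identify $\mD_K(U)$ with $\of(U_K)\otimes_W L$ in such a way that the product is given by bidifferential operators, see \cite[Rmk 1.7]{bk04}. Write a restriction map as $\sum_\nu t^\nu\rho_\nu$, with $\rho_0$ the usual restriction. Each $\rho_\nu$ is a differential operator. Indeed, by multiplicativity and induction on $|\nu|$, the expression $\rho_\nu(fg)-f\rho_\nu(g)-\rho_\nu(f)g$ is bidifferential, so $[\rho_\nu,f]$ is a differential operator of order bounded independently of $f$. Thus $\mD_K$ is described by finitely many differential and bidifferential operators, and each of them preserves the integral structures after multiplication by a power of $p$. Replacing every $t_i$ by $p^ct_i$, with $c\gg0$, we obtain a presheaf $\mD(U)=\of(U)\otimes_WL$ of flat $L$-algebras deforming $\of_{\mX}$. Its first-order deformations are still non-trivial over $K$.

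The reductions of $\mD$ modulo the powers of $p$ are induced by a local homomorphism $\varphi\colon Q\to L$. Write $\varphi(z_i)\equiv w_i+l_i(t)$ modulo $(t_0,\ldots,t_h)^2$, with $w_i\in pW$ and $l_i$ linear. Suppose that all the $l_i$ vanish at a non-zero $\lambda\in W^{h+1}$. Then the deformation over $W[\eps]$ given by $t_i=\lambda_i\eps$ is trivial modulo every power of $p$. Its commutator is therefore zero, and its class in the finitely generated module $H^1(\mX,T_{\mX/W})$ is infinitely divisible by $p$, hence zero. This is a contradiction, so the $l_i$ are linearly independent.

It follows that $\varphi$ induces an isomorphism $K[[z-w]]/(z-w)^m\cong L[1/p]$. Every $f\in J$ thus vanishes to order at least $m$ at the point $w=(w_0,\ldots,w_h)$. If $f\neq0$, write $f=p^eg$ with $g\not\equiv0$ modulo $p$. Since $w\equiv0$ modulo $p$, the reduction of $g$ lies in $(z_0,\ldots,z_h)^m$. This cannot hold for all $m$. Hence $J=0$.
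\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:def}]
A pair $(X_\Lambda,P_\Lambda)$ is the same as a flat deformation, over the classifying stack of $\mG_\Lambda$, of the representable morphism from $X_0$ to the classifying stack of $\mG_k$. This morphism is smooth, because $P_0$ is smooth. By \cite[Thm 1.4]{ols}, the obstructions, isomorphism classes and automorphisms of the liftings along a small extension are governed by the groups $\mathrm{Ext}^2$, $\mathrm{Ext}^1$ and $\mathrm{Ext}^0$ from the relative cotangent complex to $\of_{X_0}$. Here that complex is a vector bundle. So on an affine open subset of $X_0$ a lifting exists and is unique up to isomorphism.

The sheaf of automorphisms of a lifting can be computed on the trivial deformation over $k[\eps]$. Since $\mG_k$ is open in $G$, we may replace $P_0$ by $P$ for this purpose. The automorphisms are then the Poisson automorphisms $1+\eps\xi$ of $\of_Y[\eps]$ which preserve $\of_{X_0}[\eps]$. The last condition is automatic, because derivations kill $p$-th powers. Hence the sheaf of automorphisms is $\mT$, and a section $\xi$ acts on the associated algebra as $1+\eps\xi$. By Lemma \ref{lem:inj} we have $H^0(\mT)=0$ and $h^1(\mT)=h$. By Schlessinger's criterion the functor is pro-represented by a ring $S'$, with tangent space of dimension $h$.

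We show that $S'$ is formally smooth over $\fo$. Let $\Lambda'\to\Lambda$ be a small extension and $(X_\Lambda,P_\Lambda)$ a pair. Choose liftings over the members $U_i$ of $\fU$, with associated algebras $\mA'_i$, and isomorphisms $g_{ij}$ between them on the overlaps. Then $g_{ij}g_{jl}g_{li}=1+\eps\gamma_{ijl}$, and the class of $\gamma$ in $H^2(\mT)$ is the obstruction to lifting the pair. By Lemma \ref{lem:inj} it is enough to prove that $\gamma$ is a coboundary in $T_Y$.

By Lemma \ref{lem:assoc}, the presheaf $U\mapsto\mA_\Lambda(U)$ has a lifting $\mD$ over $\Lambda'$. For $U\subset U_i$ in $\fU$, the liftings $\mD(U)$ and $\mA'_i(U)$ differ by a class in the second Hochschild cohomology group of $\of(U\cap Y)$. As $Y$ is smooth and $p$ is odd, antisymmetrization identifies this group with $H^0(U\cap Y,\bigwedge^2T_Y)$, and the class with the difference of the two commutators. These bivectors do not depend on $i$ and are compatible with restrictions, so they glue to $\beta\in H^0(\bigwedge^2T_Y)$. Subtracting $\frac{\eps}{2}\beta(da,db)$ from the product $ab$ of $\mD$, we may assume that $\beta=0$. Then there are isomorphisms of liftings $\theta_i\colon\mD(U_i)\to\mA'_i(U_i)$. Each $\theta_i$ is compatible with a unique isomorphism over any smaller $U\in\fU$, because a derivation $\of(U_i\cap Y)\to\of(U\cap Y)$ extends uniquely to $\of(U\cap Y)$. On the overlaps $\theta_i^{-1}g_{ij}\theta_j=1+\eps\xi_{ij}$ for some vector fields $\xi_{ij}$, and $\gamma$ is the coboundary of $(\xi_{ij})$. So $S'$ is a power series ring in $h$ variables.

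It suffices to check finiteness modulo $\pi$. If $\pi\Lambda=0$, then $\mA_\Lambda$ is commutative and defines a deformation $Y_\Lambda$ of $Y$. Let $S_Y$ pro-represent the deformations of $Y$ over $k$-algebras. The resulting map $S_Y\to S'/\pi$ is surjective, since on tangent spaces it induces the injection $H^1(\mT)\to H^1(T_Y)$. The $p$-th power of a section of $\mA_\Lambda$ lies in $\of_{X_\Lambda}$, as one checks on a cover where $P_\Lambda$ is trivial. Hence the relative Frobenius of $Y_\Lambda$ factors through a morphism $X_\Lambda\to Y_\Lambda^{(p)}$. This is an isomorphism on the closed fibre, hence an isomorphism. Consequently $S/\pi\to S'/\pi$ is the composition of the relative Frobenius $S/\pi\cong S_Y^{(p)}\to S_Y$ with the above surjection, and it is finite.
\end{proof}

We can now return to the manifold $X$.

\begin{proof}[Proof of Theorem \ref{thm:table}]
Take a good model, as in Lemma \ref{lem:model}. The argument has three steps.

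\subsubsection*{Step 1: $F_*\of_Y$ lifts to the given model}
By Proposition \ref{prop:def}, the composition $\fo[[s_1,\ldots,s_h]]\to S\to S'$ is a finite map between domains of dimension $h+1$. It is therefore injective, and $\Spec S'\to\Spec S$ is surjective. So the homomorphism $S\to\fo$ which classifies $\mX\otimes\fo$ extends to $S'\to\fo'$, where $\fo'$ is the ring of integers of a finite extension of $\fo[1/p]$. We get compatible $\mG$-torsors on the schemes $\mX\otimes\fo'/\pi^j$, and hence compatible locally free algebras of rank $r$. By Grothendieck's existence theorem they come from a locally free algebra $\mA'$ on $\mX\otimes\fo'$, whose restriction to $X_0$ is $F_*\of_Y$.

\subsubsection*{Step 2: the generic fibre is an Azumaya algebra}
The cokernel of $A\otimes A^{\mathrm{op}}\to\End_{\fo}(A)$ is killed by some power $p^c$. By descent, the cokernel $\mathcal C$ of the corresponding map for $\mA'$ satisfies $p^c\mathcal C\subset\pi^j\mathcal C$ for all $j$. By Krull's theorem and properness, $p^c\mathcal C=0$. So the geometric generic fibre of $\mA'$ is an Azumaya algebra $\mA$ on $\mX\otimes\overline K\cong X$.

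\subsubsection*{Step 3: the cohomology table}
The sheaf $\mA'/\of$ is locally free, with special fibre $\mB^1$ and geometric generic fibre $\mE$. By Serre duality and \eqref{eq:acyclic} we have $\mathrm{Ext}^1(\mB^1,\of_{X_0})\cong H^{2n-1}(\mB^1)^\vee=0$. Thus $F_*\of_Y\cong\of_{X_0}\oplus\mB^1$, and the projection formula gives
\begin{equation}\label{eq:split}
H^i(X_0,H^{pt})\cong H^i(X_0,H^t)\oplus H^i(X_0,\mB^1(t)).
\end{equation}
In particular $H^i(X_0,H^t)$ embeds in $H^i(X_0,H^{p^et})$ for all $e$. By Serre vanishing and duality, it is zero if $t>0$ and $i>0$, and also if $t<0$ and $i<2n$. By \eqref{eq:split} the same holds for $H^i(X_0,\mB^1(t))$, while for $t=0$ all these groups vanish by \eqref{eq:acyclic}. By semicontinuity, $\mE(t)$ satisfies the same vanishings. The one remaining group is determined by $\chi(\mE(t))=\chi(\mB^1(t))=\chi(H^{pt})-\chi(H^t)$.
\end{proof}

In terms of the section ring, we have obtained the following.

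\begin{corollary}\label{cor:graded}
The module $M=\bigoplus_{t>0}H^0(X,\mE(t))$ is a graded maximal Cohen--Macaulay module of rank $p^{2n}-1$ over $R(X,H)$. Its completion at the irrelevant ideal $\fm$ is a small Cohen--Macaulay module.
\end{corollary}

\begin{proof}
By the table, $M=\bigoplus_{t\in\ZZ}H^0(X,\mE(t))$. This module is finitely generated, it has $H^0_\fm(M)=H^1_\fm(M)=0$, and $H^{i+1}_\fm(M)=\bigoplus_tH^i(X,\mE(t))=0$ for $0<i<2n$. So its depth is $2n+1$.
\end{proof}

\begin{remark}\label{rmk:modular}
Write $\mA$ as the endomorphism algebra of a twisted bundle of rank $p^n$. The case $t=0$ of the table says that this twisted bundle is simple and rigid. It is also modular. Indeed, Grothendieck--Riemann--Roch for $F$ gives $\ch(F_*\of_Y)\td(X_0)=\sum_ip^{2n-i}\td_i(X_0)$, so in rational cohomology
\[
c_2(\mA)=\frac{p^{2n-2}(p^2-1)}{12}\,c_2(X).
\]
For $r_0=p$, this is the discriminant of the rigid bundles of rank $r_0^n$ of \cite{og22,og24}.
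\end{remark}

\section{Other singularities and other manifolds}

So far we only used $\mE$ as a vector bundle. Since it is the adjoint bundle of a $\PGL_{p^n}$-torsor, its cohomology also controls the extensions of that torsor to infinitesimal neighbourhoods of $X$. This allows us to treat singularities which are not assumed to be cones. They are the hyperk\"ahler analogues of simple elliptic singularities.

\begin{theorem}\label{thm:local}
Let $(R,\fm)$ be a complete normal local $\CC$-domain with residue field $\CC$, and let $Z\to\Spec R$ be a projective resolution which is an isomorphism outside $\fm$. Suppose that the reduced closed fibre is a divisor $X$, that $X$ is a hyperk\"ahler manifold, and that $H=\of_Z(-X)|_X$ is ample. Then $R$ has a small Cohen--Macaulay module.
\end{theorem}

\begin{proof}
Let $\dim X=2n$, and take $\mA$ and $\mE$ as in Theorem \ref{thm:table}. The algebra $\mA$ corresponds to a $\PGL_{p^n}$-torsor on $X$ with adjoint bundle $\mE$. For $j\geq1$, the obstruction to extending such a torsor from the thickening $jX$ to $(j+1)X$ lies in $H^2(X,\mE(j))=0$. So the torsor extends to all thickenings. By Grothendieck's existence theorem, the adjoint bundles come from a vector bundle $\mF$ on $Z$ with $\mF|_X=\mE$.

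The sheaf $\mF|_{jX}$ is filtered by $\mE,\mE(1),\ldots,\mE(j-1)$. By the theorem on formal functions, $H^i(Z,\mF)=0$ for $i>0$. The sheaf $\mF(jX)/\mF$ is filtered by $\mE(-1),\ldots,\mE(-j)$, so it has no cohomology in degrees less than $2n$. Set $U=Z\smallsetminus X=\Spec R\smallsetminus\{\fm\}$. Passing to the limit over $j$, we find $H^i(Z,\mF)\cong H^i(U,\mF)$ for $i<2n$.

The $R$-module $M=H^0(Z,\mF)$ is finitely generated, of rank $p^{2n}-1$. We have just seen that $M=H^0(U,\mF)$ and that $H^i(U,\mF)=0$ for $0<i<2n$. Hence $H^i_\fm(M)=0$ for $i\leq2n$. Since $\dim R=2n+1$, the module $M$ is maximal Cohen--Macaulay.
\end{proof}

The acyclicity of $\mE$ is also what is needed to deal with products. By the decomposition theorem, \cite{bea}, a projective manifold with $c_1=0$ has a finite \'etale cover which is a product of abelian varieties, hyperk\"ahler manifolds and strict Calabi--Yau manifolds. The last ones have dimension at least $3$, and their structure sheaf has no intermediate cohomology.

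\begin{corollary}\label{cor:ktrivial}
Let $Z$ be a projective manifold with $c_1(Z)=0$ in $H^2(Z,\QQ)$. Suppose that the above cover is not a product of two or more strict Calabi--Yau manifolds. Then $Z$ carries an aCM bundle with respect to any given ample line bundle $H$.
\end{corollary}

\begin{proof}
The pushforward of an aCM bundle along a finite \'etale map is aCM, so we may replace $Z$ by the cover. If $Z$ is strict Calabi--Yau, we take $\of_Z$. If $Z$ has an abelian factor of positive dimension, we take the pullback of a non-trivial flat line bundle on that factor. It is acyclic by the K\"unneth formula, and Kodaira vanishing applies to all its other twists.

In the remaining case $Z=X\times Z'$ with $X$ hyperk\"ahler. As $H^1(X,\of_X)=0$, we have $H=H_1\boxtimes H_2$ with $H_1$ and $H_2$ ample. Let $\mE$ be the bundle of Theorem \ref{thm:table} for $(X,H_1)$. By the K\"unneth formula and Kodaira vanishing on $Z'$, the bundle $(\mE\boxtimes\of_{Z'})(t)$ has cohomology only in degree $0$ for $t>0$, only in the top degree for $t<0$, and none for $t=0$.
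\end{proof}

\begin{remark}
Two questions are left open. The first is the case excluded in Corollary \ref{cor:ktrivial}, where there is no symplectic form to quantize. The second is the existence of Ulrich bundles on $(X,H)$ for $H$ very ample. These have slope $\frac{2n+1}{2}H^{2n}$, whereas $c_1(\mE)=0$, so no twist of $\mE$ is Ulrich. We also have no bound on the rank of $\mE$ in terms of $n$ and $H^{2n}$, since Lemma \ref{lem:model} gives no bound on $p$.
\end{remark}

\end{document}
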